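\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\bF}{\breve F}
\newcommand{\bI}{\breve{\mathcal I}}
\newcommand{\bK}{\breve K}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\Fl}{\mathcal F\!\ell}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfmu}{\boldsymbol\mu}
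\newcommand{\tow}{\triangleleft}

\begin{document}

\title[Connected components via the building]{Connected components of affine Deligne--Lusztig varieties via the Bruhat--Tits building}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Gleason, Lim and Xu on the connected components of Hodge--Newton irreducible affine Deligne--Lusztig varieties, for all reductive groups and all parahoric levels. The argument stays in characteristic $p$, and its tools are Lang's theorem and the Bruhat order on one apartment. It treats all groups at once and applies to local fields of either characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Affine Deligne--Lusztig varieties, defined by Rapoport \cite{Rap05}, are group-theoretic models for isogeny classes on special fibers of Shimura varieties. Their connected components are the local input to the work of Kisin \cite{Kis17} and Zhou \cite{Zho20} on these isogeny classes. The components were first computed in special cases: at hyperspecial level in \cite{Vie08,CKV15,Nie18}, at very special level in \cite{Ham20}, and at parahoric level for basic classes in \cite{HZ20}, for split groups in \cite{CN17} and for unramified groups in \cite{Nie21}.

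Over $p$-adic fields, the general case is a theorem of Gleason, Lim and Xu \cite{GLX}. Their proof moves the question to moduli spaces of $p$-adic shtukas. It relies on the specialization theory of these spaces \cite{Gle21}, the unibranchness of local models \cite{GLa}, the connectedness of $p$-adic period domains \cite{GLb}, an extension of Chen's theorem on generic Mumford--Tate groups \cite{Che14}, and the finiteness theorem of \cite{HV20}.

The proof given here uses none of these results, and none of the special cases. It needs no reduction to adjoint or simple groups and no classification of root systems.

\subsection{Notations}
Let $F$ be a non-archimedean local field of residue characteristic $p$, let $\bF$ be the completion of its maximal unramified extension, and let $\varphi$ be the Frobenius of $\bF/F$. Write $I$ for the inertia group. Let $G$ be a connected reductive group over $F$, let $\calK$ be a parahoric model of $G$, and let $\bI$ be a $\varphi$-stable Iwahori subgroup contained in $\bK=\calK(O_{\bF})$.

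Fix a geometric conjugacy class $\bfmu$ of cocharacters, with dominant representative $\mu$ and admissible set $\Adm(\mu)$. Fix $b\in G(\bF)$, with $\varphi$-conjugacy class $\bfb$. The associated affine Deligne--Lusztig variety is the closed perfect subscheme of the partial affine flag variety with $\bar{\mathbb F}_p$-points
\[
X^{\calK}_\mu(b)=\{g\bK\mid g^{-1}b\varphi(g)\in \bK\Adm(\mu)\bK\}.
\]
For $\bK=\bI$ we write $X_\mu(b)$.

Let $\kappa_G\colon G(\bF)\to\pi_1(G)_I$ be the Kottwitz homomorphism, and let $[\mu]$ be the class of $\mu$ in $\pi_1(G)_I$. If $\bfb\in B(G,\bfmu)$, the solutions $\gamma$ of $\varphi(\gamma)-\gamma=[\mu]-\kappa_G(b)$ form a coset $c_{b,\mu}\pi_1(G)_I^\varphi$, and $\kappa_G$ induces a map
\[
\omega_G\colon \pi_0(X^{\calK}_\mu(b))\to c_{b,\mu}\pi_1(G)_I^\varphi .
\]
Let $\mu^\diamond$ be the Galois average of $\mu$ for the $L$-action, and let $\nu_\bfb$ be the dominant Newton point. The pair $(\bfb,\bfmu)$ is \emph{HN-irreducible} if $\bfb\in B(G,\bfmu)$ and every simple coroot has a strictly positive coefficient in $\mu^\diamond-\nu_\bfb$.

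\subsection{Main Results}
The statement in question appears as \cite[Conjecture 5.4]{Zho20} and \cite[Conjecture 1.1]{GLX}.

\begin{conjecture}\label{conj}
The map $\omega_G$ is bijective whenever $(\bfb,\bfmu)$ is HN-irreducible.
\end{conjecture}

\begin{theorem}[Theorem \ref{mainmain}]\label{main}
Conjecture \ref{conj} is true for every $F$, every $(G,b,\mu)$ and every parahoric $\calK$.
\end{theorem}

\begin{remark}
For $F=\mathbb Q_p$ this is the main theorem \cite[Theorem 1.2]{GLX}. That paper extends it to finite extensions of $\mathbb Q_p$, but does not treat equal characteristic. It also proves a converse for quasisplit groups, and results on infinite level and on crystalline representations. We do not reprove those.
\end{remark}

Apart from standard facts on $B(G)$, buildings and affine flag varieties, we quote one result. It is due to He \cite[Theorem 1.1]{He16}, and is stated for general $G$ and $F$ in \cite[Theorem 2.1]{HZ20}.

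\begin{theorem}[He]\label{He}
If $\bfb\in B(G,\bfmu)$, then $X_\mu(b)$ is non-empty and the projection $X_\mu(b)\to X^\calK_\mu(b)$ is surjective.
\end{theorem}

We use it only at the very end, to see that $\omega_G$ is onto and to pass from Iwahori level to level $\calK$.

\subsection{Rough sketch of the argument}
Let $\theta=b\varphi$ act on the building of $G$ over $\bF$. At Iwahori level, a fiber of $\kappa_G$ on $X_\mu(b)$ is the set $X$ of alcoves $x$ such that $x$ and $\theta x$ are in admissible relative position. We must show that $X$ is connected. Call an alcove of a $\theta$-stable apartment \emph{straight} if its $\theta$-orbit crosses no wall twice. There are three steps.

\begin{enumerate}
\item Fix a straight alcove in $X$. Every component of $X$ contains a straight alcove that shares a $\theta$-stable apartment with it. So it suffices to connect the set $\Lambda$ of straight alcoves of $X$ in one such apartment.
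\item The set $\Lambda$ has a partial order $\preceq$. If $c\preceq d$, then we can move $c$ closer to $d$ inside its component, unless $\theta c$ is already as close to $\theta d$ as admissibility with respect to $c$ allows. In that case we call $c$ \emph{blocked} below $d$.
\item Being blocked is transitive, and by HN-irreducibility only finitely many alcoves are blocked below a given one. So there is a $d$ below which only $d$ is blocked. By (2), every $c\preceq d$ is connected to $d$. A suitable translate of $d$ lies above any two given elements of $\Lambda$.
\end{enumerate}

\begin{example}
Let $G=\mathrm{SL}_2$, $b=\alpha^\vee(\varpi)$ and $\mu=2\alpha^\vee$. Then $\theta$ shifts a line of the tree by two edges, and $X$ consists of the edges that $\theta$ moves by at most four steps. An edge that touches the line is moved by at most three steps. So the projective lines of edges at the vertices of the line lie in $X$, and they join consecutive straight alcoves.
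\end{example}

\subsection{More on the arguments}
Several of the ideas have earlier sources. Step (1) sharpens \cite[Theorem 4.1]{HZ20}, which says that every component meets a straight stratum. He and Zhou play properness against quasi-affineness of the strata, whereas we only need that Schubert cells are affine. Our form of Lang's theorem is close to the theory of fundamental alcoves and straight elements in \cite{GHKR10,He14}.

Joining points by products of Frobenius twists of a root element is the method of \cite{Vie08,CKV15,Nie18,Nie21}. What differs in step (2) is that the root comes from a Bruhat cover pointing towards $d$. The end point of the move is then given by a periodic analogue of Little's bumping algorithm \cite{Lit03,LS06}. We identify it through twisted Demazure powers, which He \cite{He21} used to compute generic Newton points, so no commutators have to be computed.

The blocked alcoves of step (3) are fixed points of an operation that moves by $\mu$ and then undoes Frobenius, as are Laffaille's strongly divisible lattices \cite{Laf80}. HN-irreducibility enters once, in Proposition \ref{finite}. As in \cite{Che14} and \cite[\S 5]{GLX}, it is used by pairing $\mu^\diamond-\nu_\bfb$ with a dominant vector.

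\subsection{Organization}
In \S\ref{setup} we translate the problem to the building. Steps (1), (2) and (3) are carried out in \S\ref{geometry}, \S\ref{bumping} and \S\ref{HN}. They are combined in \S\ref{proofs}.

\section{Group-theoretic setup}\label{setup}

General references are \cite{BT,HR08} for Bruhat--Tits theory and \cite{AB08,BB05} for buildings and the Bruhat order.

\begin{para}\label{apartments}
Let $S$ be a maximal $\bF$-split torus of $G$, defined over $F$, whose apartment contains the alcove of $\bI$. Let $T$ be its centralizer. The Iwahori--Weyl group is
\[
\widetilde W=X_*(T)_I\rtimes W_0=W^{\rm a}\rtimes\Omega,
\]
where $(W^{\rm a},\mathbb S)$ is the affine Weyl group of a reduced root system $\Sigma$, and $\Omega\cong\pi_1(G)_I$. The set $\Adm(\mu)$ consists of the $w\in\widetilde W$ such that $w\le t_\lambda$ for some $W_0$-conjugate $\lambda$ of the image of $\mu$ in $X_*(T)_I$. It lies in a single coset $W^{\rm a}\tau$ with $\tau\in\Omega$.

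We work in the reduced building of $G_{\bF}$. The apartment of $S$ is an affine space under $V=X_*(T^{\rm ad})_I\otimes\mathbb R$, normalized so that $t_\lambda$ is the translation by $\lambda$. We use the same letters for $\mu$, $\mu^\diamond$, $\nu_\bfb$ and their images in $V$. The linear part of $\varphi$ lies in $W_0\varphi_0$, where $\varphi_0$ preserves the dominant chamber, and $\mu^\diamond$ is the $\varphi_0$-average of $\mu$. Fix a scalar product $(\ ,\ )$ on $V$ invariant under $W_0$ and $\varphi_0$.

The group $G_1=\ker\kappa_G$ acts transitively on apartments, and we use it to transport these structures to any apartment $\calA$. The direction of $\calA$ is then identified with $V$ up to $W_0$, so we may declare any Weyl chamber of $\calA$ to be the dominant one.

An \emph{affine root} of $\calA$ is a function $a=\alpha+n$ with $\alpha\in\Sigma$ and $n\in\mathbb Z$. We write $\dot a=\alpha$ for its gradient and $s_a$ for the reflection in its wall. For an alcove $c$, the notation $a(c)>0$ means that $a$ is positive on $c$. Let $U_a\subset G_1$ be the root group of the half-apartment $\{a\geq 0\}$. An element $u\in U_a\smallsetminus U_{a+1}$ fixes exactly this half of $\calA$, and $u\in U_{-a}nU_{-a}$ for an element $n$ that acts on $\calA$ as $s_a$.
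\end{para}

\begin{para}
The set of alcoves of the building is $G_1/\bI$. Let $\delta(x,y)\in W^{\rm a}$ be the relative position of two alcoves, let $\ell(x,y)$ be its length, and let $\bI_x$ be the stabilizer of $x$ in $G_1$. If $c$ is an alcove of $\calA$ and $w\in W^{\rm a}$, then $cw$ denotes the alcove of $\calA$ with $\delta(c,cw)=w$. For alcoves $c,e,o$ of $\calA$ put
\[
R(c,e)=\{a\mid a(c)<0<a(e)\},
\]
so that $\ell(c,e)=\#R(c,e)$. We say that $e$ is \emph{between} $c$ and $o$ if $\ell(c,o)=\ell(c,e)+\ell(e,o)$. Equivalently, no wall separates $e$ from both $c$ and $o$. A product in $W^{\rm a}$ is \emph{reduced} if the lengths add. We use three standard facts.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Let $t$ be the reflection in a wall of $\calA$. Then $\delta(c,te)=\delta(tc,e)$. This element is smaller than $\delta(c,e)$ in the Bruhat order if the wall separates $c$ from $e$, and larger otherwise.
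\item\label{B2} The Demazure product $u*v=\max\{u'v'\mid u'\le u,\ v'\le v\}$ is associative and order-preserving. It equals $uv$ if $uv$ is reduced, and has length less than $\ell(u)+\ell(v)$ otherwise. Any three alcoves of the building satisfy
\[
\delta(x,z)\le\delta(x,y)*\delta(y,z),
\]
with equality if $\delta(x,y)\delta(y,z)$ is reduced.
\item\label{B3} For $s\in\mathbb S$, let $c\tow_o s$ be whichever of $c$ and $cs$ is closer to $o$. For a reduced word $v=s_1\cdots s_r$, put $c\tow_o v=(\cdots(c\tow_o s_1)\cdots)\tow_o s_r$. This alcove is between $c$ and $o$. It is the unique alcove closest to $o$ in $\{cv'\mid v'\le v\}$, so it does not depend on the word.
\end{enumerate}
For the minimality in \ref{B3}, recall that $u\mapsto\min(u,us)$ preserves the Bruhat order. Induction on $r$ then gives $\delta(o,c\tow_o v)\le\delta(o,cv')$ for all $v'\le v$.
\end{para}

\begin{para}\label{positive}
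Put $A=\Adm(\mu)\tau^{-1}\subset W^{\rm a}$. This is a finite lower set for the Bruhat order. For any alcove $c$ of $\calA$, its maximal elements are the $\delta(c,c+\lambda)$ with $\lambda\in W_0\mu$.

Once a dominant chamber of $\calA$ is chosen, we put
\[
v_c=\delta(c,c+\mu)\in A,
\]
and we call a pair $(c,e)$ \emph{positive} if $\dot a>0$ for all $a\in R(c,e)$. For instance, $(c,c+\lambda)$ is positive when $\lambda$ is dominant. If $(c,e)$ and $(e,o)$ are positive, then $e$ is between $c$ and $o$.
\end{para}

The next lemma is due to Haines and He \cite[Corollary 4.4]{HH17}. We include a condensed form of their argument.

\begin{lemma}\label{HH}
If $(c,e)$ is positive and $\delta(c,e)\in A$, then $\delta(c,e)\le v_c$.
\end{lemma}

\begin{proof}
Write $f\uparrow f'$ if $f'$ is reached from $f$ by a sequence of moves $f\mapsto s_af$ with $\dot a>0$ and $a(f)<0$. This relation is invariant under translation by $\mu$. Reflecting in two consecutive walls shows that $f\uparrow f+\alpha^\vee$ for $\alpha>0$.

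We claim that $e\uparrow c+\mu$ for every pair with $\delta(c,e)\in A$, positive or not. Use descending induction on $\ell(c,e)$. If $\delta(c,e)$ is maximal in $A$, then $e=c+\lambda$, where $\mu-\lambda$ is a sum of positive coroots. Otherwise there is an $a$ with $\dot a>0$ and
\[
\delta(c,e)<\delta(c,s_ae)=\delta(s_ac,e)\in A .
\]
By \ref{B1}, $a$ has the same sign on $c$ and $e$. If the sign is negative, then $e\uparrow s_ae\uparrow c+\mu$. If it is positive, then $e\uparrow (s_ac)+\mu\uparrow c+\mu$. This proves the claim.

Now let $o=c-\lambda$, where $\lambda$ is a dominant element of the coroot lattice so regular that all affine roots used in $e\uparrow c+\mu$ are negative on $o$. By \ref{B1} we have $\delta(o,e)\le\delta(o,c+\mu)$, that is, $\delta(o,c)\delta(c,e)\le\delta(o,c)v_c$. If $(c,e)$ is positive, both products are reduced, so $\delta(o,c)$ can be cancelled.
\end{proof}

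\begin{para}\label{X}
Until \S\ref{last} we assume that $\kappa_G(b)=[\mu]$. Let $\theta=b\varphi$ act on the building, and let it act on $G(\bF)$ by $\theta(g)=b\varphi(g)b^{-1}$. Then
\[
\theta(gx)=\theta(g)\,\theta x,\qquad \delta(\theta x,\theta y)=\vartheta(\delta(x,y)),
\]
where $\vartheta=\mathrm{Ad}(\tau)\circ\varphi$ is an automorphism of $(W^{\rm a},\mathbb S)$.

The alcoves are the points of the neutral component $\Fl^0$ of the affine flag variety. For $x=g\bI$ with $g\in G_1$ we have $\theta x=b\varphi(g)\tau^{-1}\bI$. Therefore
\[
X:=X_\mu(b)\cap\Fl^0=\{x\mid \delta(x,\theta x)\in A\}.
\]
The group $J=G_1^\theta$ acts on $X$. We write $x\sim y$ if $x$ and $y$ lie in the same connected component of $X$.
\end{para}

\begin{para}\label{newton}
Let $\calA$ be a $\theta$-stable apartment. The linear part of $\theta$ on $\calA$ lies in $W_0\varphi_0$. Let $V^\theta$ be its fixed space. Some power $\theta^{m_0}$ with $m_0\geq1$ is the translation by a vector $m_0\nu$ with $\nu\in V^\theta$. The vector $\nu$ is the image of the Newton homomorphism of $b$, so its dominant conjugate is $\nu_\bfb$.

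Let $M\subset G_{\bF}$ be the centralizer of the Newton homomorphism. Its walls in $\calA$ are those with $\langle\dot a,\nu\rangle=0$. The restriction of $\theta$ to $M(\bF)$ is the Frobenius of the $F$-form $J_b$ of $M$ \cite[\S\S3--4]{Kot97}.
\end{para}

\begin{definition}
An alcove $c$ of a $\theta$-stable apartment is \emph{straight} if $\langle\dot a,\nu\rangle>0$ for all $a\in R(c,\theta c)$.
\end{definition}

Thus, along the orbit $(\theta^nc)_{n\in\mathbb Z}$ of a straight alcove, the sign of $a$ can change from $-$ to $+$ only if $\langle\dot a,\nu\rangle>0$, and from $+$ to $-$ only if $\langle\dot a,\nu\rangle<0$.

\begin{lemma}\label{exists}
Some $\theta$-stable apartment contains a straight alcove.
\end{lemma}

\begin{proof}
By Bruhat--Tits theory for $J_b$, the group $M$ has a $\theta$-stable maximal split torus whose apartment contains a $\theta$-stable alcove of $M$. This gives a $\theta$-stable apartment $\calA$ of $G$, together with a $\theta$-stable component $D$ of the complement of the walls of $M$ in $\calA$. The set $D$ is convex and stable under $\mathbb R\nu$. For $z\in D$, the point
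\[
z'=\frac1{m_0}\sum_{i=0}^{m_0-1}(\theta^iz-i\nu)
\]
lies in $D$ and satisfies $\theta z'=z'+\nu$. After adding a real multiple of $\nu$, we may assume that $z'$ lies on no wall. The alcove containing $z'$ is straight.
\end{proof}

\section{Geometric background}\label{geometry}

\subsection{Schubert cells and contraction}\label{schubert}
All schemes are perfect schemes over $\bar{\mathbb F}_p$, and we identify them with their $\bar{\mathbb F}_p$-points. For alcoves $d$ and $x$, the orbit $\bI_dx$ is a perfect affine space. Its closure is $\{y\mid\delta(d,y)\le\delta(d,x)\}$, and is perfectly projective \cite{PR08,Zhu17,BS17}. The subset $X\subset\Fl^0$ is closed. The groups $\bI_d$ and $U_a$ are connected pro-algebraic groups.

Choose a dominant chamber in an apartment $\calA$, and let $U^+$ be the group generated by the $U_a$ with $\dot a>0$. Some cocharacter $\chi$ of the split torus of $\calA$ contracts $U^+$. So for $u\in U^+$ the map
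\[
z\mapsto u_z=\chi([z])\,u\,\chi([z])^{-1},
\]
where $[z]$ is the Teichm\"uller lift, extends to $\mathbb A^1$ with $u_0=1$. Let $c$ and $e$ be alcoves of $\calA$. Since $\chi([z])$ fixes them, and by passing to the limit, we get
\begin{equation}\label{contract}
\delta(c,u_ze)=\delta(c,ue)\quad(z\neq0),\qquad\qquad \delta(c,e)\le\delta(c,ue).
\end{equation}

\subsection{Lang's theorem along a ray}\label{lang}
Let $d$ be a straight alcove of a $\theta$-stable apartment $\calA$, and put
\[
H=H(d)=\bigcap_{n\ge0}\bI_{\theta^{-n}d}.
\]
Then $\theta(H)\subset H$. By straightness, $a$ is positive on all $\theta^{-n}d$ with $n\geq 0$ if and only if $a(d)>0$ and $\langle\dot a,\nu\rangle\le0$. Let $N$ be the group generated by the $U_a$ with $\langle\dot a,\nu\rangle<0$. The decomposition of $\bI_d$ into root groups gives
\[
H=H_N\rtimes H_M,\qquad H_N=\bI_d\cap N,\qquad H_M=\bI_d\cap M(\bF).
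\]
The group $H_M$ is a $\theta$-stable Iwahori subgroup of $M(\bF)$, so it comes from an Iwahori group scheme of $J_b$ over $O_F$. Since $\theta^{m_0}(U_a)=U_{a-m_0\langle\dot a,\nu\rangle}$, the groups $\theta^r(H_N)$ shrink to $1$ as $r\to+\infty$ and exhaust $N$ as $r\to-\infty$.

For $r\geq1$, let $\bar H$ be the quotient of $H$ by the closed normal subgroup generated by $\theta^r(H_N)$ and the $r$-th congruence subgroup of $H_M$. It is a connected perfect algebraic group on which $\theta$ induces an endomorphism. Bars denote images in $\bar H$. For large $r$ the kernel fixes all alcoves within a given distance of $d$. We always take $r$ so large that $\bar H$ acts on the alcoves under discussion.

Put $L(g)=g^{-1}\theta(g)$. For every alcove $e$ and every $g\in G_1$ we have
\begin{equation}\label{langeq}
\delta\bigl(ge,\theta(ge)\bigr)=\delta\bigl(e,L(g)\,\theta e\bigr).
\end{equation}

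\begin{lemma}\label{langlemma}
The map $L\colon\bar H\to\bar H$ is a finite \'etale Galois covering with group $\bar H^\theta$. Every element of $\bar H^\theta$ lifts to $H^\theta$.
\end{lemma}

\begin{proof}
Let $\bar H$ act on itself by $h\cdot g=g^{-1}h\theta(g)$. As $h\cdot h=\theta(h)$, every orbit meets $\theta^r(\bar H)=\bar H_M$. On $\bar H_M$ the map $\theta$ is a Frobenius, so the action is transitive by Lang's theorem. The orbit map of $1$ is $L$, and the stabilizer of $1$ is the finite group $\bar H^\theta=\bar H_M^\theta$. Its elements lift because the Iwahori group scheme of $J_b$ is smooth.
\end{proof}

\begin{remark}\label{symmetry}
Everything in \S\ref{lang} remains true with $(\theta,\nu)$ replaced by $(\theta^{-1},-\nu)$. The straight alcoves are the same. Lang's theorem holds for the inverse of a Frobenius, because $g^{-1}\theta^{-1}(g)=\theta^{-1}(L(g))^{-1}$.
\end{remark}

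\subsection{Reduction to straight alcoves}
Let $d$ be a straight alcove of a $\theta$-stable apartment $\calA$. We do not assume that $d\in X$.

\begin{proposition}\label{retract}
For every $x\in X$ there are an alcove $e\in X$ of $\calA$ and an element $j\in J$ such that
\begin{enumerate}
\item $\delta(\theta^{-n}d,e)=\delta(\theta^{-n}d,x)$ for all large $n$, and $\ell(d,e)\le\ell(d,x)$;
\item $jd=d$ and $x\sim je$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Iwasawa decomposition of $G$ and the Bruhat decomposition of $M$, we can write $x=ge$ with $e$ in $\calA$ and $g\in N\rtimes H_M$. This group is the union of the groups $H(\theta^{-n}d)$. So $g\in H:=H(o)$ for some $o=\theta^{-n_0}d$, which gives the first part of (1). The retraction onto $\calA$ centered at $o$ sends $x$ to $e$, fixes $d$ and does not increase distances. This gives the second part.

The closed set
\[
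E=\{h\in H\mid\delta(e,h\,\theta e)\in A\}
\]
contains $L(g)$ by \eqref{langeq}. We claim that $E$ is connected and contains $1$. Choose the dominant chamber so that a vector pointing from $e$ to $o$ is dominant. Then an affine root with $\dot a<0$ that is positive on $o$ is positive on $e$. So the Iwahori decomposition reads $H=H^-\cdot(H\cap U^+)$, where the subgroup $H^-$, which includes the torus part, is connected and fixes $e$. Let $h=h^-u\in E$. Then $E$ contains $H^-u$, and by \eqref{contract} it contains the path $u_z$ from $u$ to $1$. This proves the claim. In particular $e\in X$.

By Lemma \ref{langlemma}, the group $\bar H^\theta$ permutes the components of $L^{-1}(\bar E)$ transitively. So $\bar g$ lies in the same component as $\bar\jmath$ for some $j\in H^\theta\subset J$. By \eqref{langeq}, the orbit map of $e$ sends $L^{-1}(\bar E)$ into $X$. Hence $x\sim je$. Finally $j$ fixes $o$ and commutes with $\theta$, so it fixes $d$.
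\end{proof}

\begin{proposition}\label{straight}
For every connected component $Z$ of $X$ there is a $j\in J$ with $jd=d$ such that $Z$ contains a straight alcove of the $\theta$-stable apartment $j\calA$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{retract} to a point of $Z$ at minimal distance from $d$, and replace $\calA$ by $j\calA$. We obtain an alcove $c\in Z$ of $\calA$ at minimal distance from $d$. Then $Z$ misses the boundary of the cell $\bI_dc$. So $Z\cap\bI_dc$ is both affine and proper, hence finite. We show that $c$ is straight. Let $a\in R(c,\theta c)$.

We claim that $a(\theta^{-n}d)<0$ for some $n\ge0$. If not, then $U_a\subset H=H(d)$. Let $C$ be the identity component of the stabilizer of $c$ in $\bar H$, and let $Y$ be the closure of $C\bar U_a$. Then $Y$ is irreducible, and $\dim Y>\dim C$ because $U_a$ does not fix $c$. As $U_a$ fixes $\theta c$, we have $\delta(c,h\,\theta c)\le\delta(c,\theta c)$ for all $h\in Y$. Let $Y'$ be the connected component of $1$ in $L^{-1}(Y)$. By \eqref{langeq}, the connected set $Y'c$ lies in the finite set $Z\cap\bI_dc$. Hence $Y'\subset C$. But $\dim Y'=\dim Y$ by Lemma \ref{langlemma}, a contradiction.

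By Remark \ref{symmetry}, the same argument applies to $\theta^{-1}$ and the affine root $-a\circ\theta\in R(c,\theta^{-1}c)$. It shows that $a(\theta^nd)>0$ for some $n\ge1$. So the sign of $a$ changes from $-$ to $+$ along the orbit of $d$. Since $d$ is straight, $\langle\dot a,\nu\rangle>0$.
\end{proof}

\section{Bumping}\label{bumping}

In \S\S\ref{bumping}--\ref{HN} we fix a $\theta$-stable apartment $\calA$. Let $\Lambda$ be the set of straight alcoves of $\calA$ that lie in $X$.

\subsection{A partial order}
Choose $\xi\in V^\theta$ in the coroot lattice such that, for all $\alpha\in\Sigma$,
\[
\langle\alpha,\nu\rangle>0\ \Longrightarrow\ \langle\alpha,\xi\rangle>0,
\qquad\qquad
\langle\alpha,\xi\rangle=0\ \Longrightarrow\ \alpha|_{V^\theta}=0 .
\]
A multiple of a general rational point of $V^\theta$ near $\nu$ will do. Choose the dominant chamber so that $\xi$ is dominant. Then $\nu$ is dominant too, so $\nu=\nu_\bfb$. For alcoves of $\calA$, define
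\[
c\preceq e\quad\Longleftrightarrow\quad\langle\dot a,\xi\rangle>0\ \text{ for all }a\in R(c,e).
\]
This is a partial order, preserved by $\theta$ and by translation by $\xi$. If $c\preceq o$, then $(c,o)$ is positive, and the alcoves between $c$ and $o$ are exactly the $e$ with $c\preceq e\preceq o$.

\begin{lemma}\label{order}
\begin{enumerate}
\item An alcove $c$ is straight if and only if $c\preceq\theta c$.
\item If $c$ and $d$ are straight, then $c\preceq d+n\xi$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $c$ is straight, then $c\preceq\theta c$ by the choice of $\xi$. Conversely, if $c\preceq\theta c$, then $\theta c$ is between $c$ and $\theta^{m_0}c=c+m_0\nu$. So $R(c,\theta c)\subset R(c,c+m_0\nu)$, and $c$ is straight.

(2) For large $n$, no $a\in R(c,d+n\xi)$ has $\langle\dot a,\xi\rangle<0$. Suppose that $\langle\dot a,\xi\rangle=0$. Then $\dot a$ vanishes on $V^\theta$, so the function $\sum_{i=0}^{m_0-1}a\circ\theta^i$ is constant. Also $\langle\dot a,\nu\rangle=0$, so $a$ has constant sign along the orbit of a straight alcove. This sign is that of the constant. Hence $a$ has the same sign on $c$, $d$ and $d+n\xi$.
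\end{proof}

By Lemma \ref{HH}, every $c\in\Lambda$ satisfies
\begin{equation}\label{belowv}
\delta(c,\theta c)\le v_c .
\end{equation}

\begin{definition}
Let $c,d\in\Lambda$. We say that $c$ is \emph{blocked below} $d$ if
\[
c\preceq d\qquad\text{and}\qquad c\tow_{\theta d}v_c=\theta c .
\]
Let $\Bl(d)$ be the set of such $c$.
\end{definition}

By \ref{B3}, the second condition says that $\theta c$ is the alcove closest to $\theta d$ in $\{cv\mid v\le v_c\}$. In particular $d\in\Bl(d)$, by \eqref{belowv}.

\subsection{The bumping algorithm}

\begin{lemma}\label{cover}
Let $e$ be between $c$ and $o$. Suppose that $\delta(c,e)\le v$ and $e\ne c\tow_ov$. Then there is an alcove $e'$ between $c$ and $o$ with
\[
\delta(c,e)<\delta(c,e')\le v\qquad\text{and}\qquad\ell(c,e')=\ell(c,e)+1 .
\]
\end{lemma}

\begin{proof}
We use induction on $\ell(v)$. The hypotheses exclude $v=1$. Write $v=sv'$ with $s\in\mathbb S$ and $v'<v$. Put $u=\delta(c,e)$, and consider the wall between $c$ and $cs$.

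Suppose that it does not separate $c$ from $o$. Then it does not separate $c$ from $e$. So $su>u$, and hence $u\le v'$. As $c\tow_ov=c\tow_ov'$, the induction hypothesis for $(c,v')$ applies.

Suppose that it separates $o$ from both $c$ and $e$. Let $e'$ be the reflection of $e$ in this wall. Then $\delta(c,e')=su$ and $u<su\le v$. By \ref{B1} we have $\ell(e',o)<\ell(e,o)$, so $e'$ is between $c$ and $o$.

Suppose finally that it separates $c$ from both $e$ and $o$. Then $e$ is between $cs$ and $o$, we have $\delta(cs,e)=su\le v'$, and $cs\tow_ov'=c\tow_ov$. The induction hypothesis for $(cs,v')$ gives an alcove $e'$ between $cs$ and $o$. It is between $c$ and $o$, and the product $\delta(c,e')=s\,\delta(cs,e')$ is reduced. So $e'$ has the required properties.
\end{proof}

For $w\in W^{\rm a}$ put $w^{(n)}=w*\vartheta(w)*\cdots*\vartheta^{n-1}(w)$.

\begin{proposition}\label{bump}
Let $c,d\in\Lambda$ with $c\preceq d$ and $c\notin\Bl(d)$. There are an affine root $a$ and an alcove $c'\in\Lambda$ such that, with $w=\delta(c,s_a\theta c)$:
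\begin{enumerate}
\item $a$ is negative on $c$ and $\theta c$ and positive on $\theta d$; moreover $w\in A$ and $\ell(w)=\ell(c,\theta c)+1$;
\item $c'\preceq d$ and $\ell(c',d)<\ell(c,d)$;
\item $w^{(n)}=\delta(c,\theta^nc')$ for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $c\preceq\theta c\preceq\theta d$. By \eqref{belowv}, Lemma \ref{cover} applies to $e=\theta c$, $o=\theta d$ and $v=v_c$. The two elements of a Bruhat cover differ by a reflection, so $e'=s_a\theta c$ for an affine root $a$, which we take negative on $c$. By \ref{B1} it is negative on $\theta c$. So it is positive on $e'$, and hence on $\theta d$. This gives (1).

Put $c_0=c$ and $c_1=\theta^{-1}e'$. We construct alcoves $c_i=t_ic_{i-1}$, where the $t_i$ are reflections, such that
\begin{equation}\label{inv}
c_{i-1}\preceq\theta c_i\preceq\theta d,\qquad\delta(c_{i-1},\theta c_i)=w,\qquad\ell(c_i,d)=\ell(c_{i-1},d)-1 .
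\end{equation}
This holds for $i=1$, since $\theta c$ and $e'$ are both between $c$ and $\theta d$. Suppose that it holds up to $i$. Both $c_{i-1}$ and $c_i$ are $\preceq d$, and $d\preceq\theta d$. Therefore
\begin{equation}\label{dist}
\ell(c_i,\theta d)=\ell(c_{i-1},\theta d)-1=\ell(w)+\ell(\theta c_i,\theta d)-1 .
\end{equation}
In particular, the wall of $t_i$ separates $c_{i-1}$ from $\theta d$.

If this wall does not separate $c_{i-1}$ from $\theta c_i$, define $c_{i+1}$ by $\theta c_{i+1}=t_i\theta c_i$. Then $\delta(c_i,\theta c_{i+1})=w$. The wall separates $\theta c_i$ from $\theta d$, so $\ell(\theta c_{i+1},\theta d)\le\ell(\theta c_i,\theta d)-1$. By \eqref{dist} and the triangle inequality, this is an equality and $\theta c_{i+1}$ is between $c_i$ and $\theta d$. Thus \eqref{inv} holds for $i+1$.

Since $\ell(c_i,d)$ decreases, we reach an index $m\geq1$ such that the wall of $t_m$ separates $c_{m-1}$ from $\theta c_m$. Put $c'=c_m$. By \ref{B1} we have $\delta(c',\theta c')<w$, so $c'\in X$. By \eqref{dist} and the triangle inequality, $\ell(c',\theta c')=\ell(w)-1$ and $\theta c'$ is between $c'$ and $\theta d$. Hence $c'\preceq\theta c'$. So $c'\in\Lambda$, and (2) holds.

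We prove (3) for all $n\ge m$. By \eqref{inv} we have a chain
\begin{equation}\label{chain}
c\preceq\theta c_1\preceq\theta^2c_2\preceq\cdots\preceq\theta^mc'\preceq\theta^{m+1}c'\preceq\cdots,
\end{equation}
whose first $m$ steps have relative positions $w,\vartheta(w),\dots,\vartheta^{m-1}(w)$. This gives the case $n=m$. Assume the case $n$. By \ref{B2} and \eqref{chain},
\[
\delta(c,\theta^{n+1}c')\le w^{(n)}*\vartheta^n(w),\qquad\ell(c,\theta^{n+1}c')=\ell(w^{(n)})+\ell(w)-1 .
\]
So it suffices to show that $w^{(n)}\vartheta^n(w)$ is not reduced, that is, that $c'$ is not between $\theta^{-n}c$ and $c'w$. Now $c'w=t_m\theta c'$ lies on the same side of the wall of $t_m$ as $c_{m-1}$. So does $\theta^{-n}c$, because $\theta^{-n}c\preceq c_{m-1}\preceq\theta c'$. Thus this wall separates $c'$ from both alcoves.
\end{proof}

\subsection{A bump stays in one component}

\begin{proposition}\label{connect}
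In the situation of Proposition \ref{bump}, we have $c\sim c'$.
\end{proposition}

\begin{proof}
As $a\in R(\theta c,\theta d)$, we have $\langle\dot a,\xi\rangle>0$. It follows that $\langle\dot a,\nu\rangle\ge0$, that $\theta^i(U_a)\subset U^+$ for all $i\in\mathbb Z$, and that $a(\theta^id)>0$ for all $i\ge1$. So the sets
\[
Q_n=\theta^{-n}(U_a)\cdots\theta^{-2}(U_a)\,\theta^{-1}(U_a)
\]
form an increasing sequence in $\bI_d$. The group $U_{-a}$ fixes $c$ and $\theta c$. By \P\ref{apartments}, and because $U_a\smallsetminus U_{a+1}$ is dense in $U_a$, we get
\begin{equation}\label{rootgroup}
\delta(c,u\,\theta c)\le w\ \text{ for all }u\in U_a,\quad\text{with equality if }u\notin U_{a+1}.
\end{equation}

\emph{Step 1. There is an $x\in X$ with $x\sim c$ and $\delta(x,\theta x)=w$, such that $x\in Q_nc$ for all large $n$.}

Suppose that $\langle\dot a,\nu\rangle>0$. Then the groups $\theta^{-n}(U_a)$ shrink to $1$. So for $u\in U_a$ the limit
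\[
g(u)=\lim_{n\to\infty}\theta^{-n}(u)\cdots\theta^{-1}(u)
\]
exists, and $L(g(u))=u$. Only finitely many of the groups $\theta^{-n}(U_a)$ act non-trivially on $\bI_dc$. Hence $u\mapsto g(u)c$ is a morphism on the connected group $U_a$, with values in $Q_nc$ for large $n$. By \eqref{langeq} and \eqref{rootgroup} it lands in $X$. Take $x=g(u)c$ with $u\notin U_{a+1}$.

Suppose that $\langle\dot a,\nu\rangle=0$. Then the sequence $\theta^i(U_a)$ is periodic and lies in the subgroup $H_M$ of $H(d)$. Its terms generate a closed connected $\theta$-stable subgroup of $\bar H_M$, which equals $\bar Q_n$ for large $n$. By Lang's theorem for this subgroup, the component of $1$ in $L^{-1}(\bar U_a)\cap\bar Q_n$ maps onto $\bar U_a$. By \eqref{langeq} and \eqref{rootgroup}, this component moves $c$ inside $X$. Take $x=gc$, where $g$ is a point of the component such that $L(g)=\bar u$ with $u\notin U_{a+1}$.

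\emph{Step 2. The element $y_n=\delta(c,\theta^nx)$ equals $\delta(c,\theta^nc')$ for all large $n$.}

For large $n$ we can write $\theta^nx=u_0u_1\cdots u_{n-1}\theta^nc$ with $u_i\in\theta^i(U_a)$. The alcoves $x_i=u_0\cdots u_{i-1}\theta^ic$ lead from $c$ to $\theta^nx$, and $\delta(x_i,x_{i+1})\le\vartheta^i(w)$ by \eqref{rootgroup}. By \ref{B2} and Proposition \ref{bump}(3),
\[
y_n\le w^{(n)}=\delta(c,\theta^nc').
\]

For the opposite inequality put $l=\ell(c,\theta c)=\ell(w)-1$. Since $\theta^nx\in U^+\theta^nc$, formula \eqref{contract} gives $y_n\ge\delta(c,\theta^nc)$ for all $n\geq0$. In particular $\ell(y_n)\ge nl$. On the other hand,
\[
\ell(y_{n+1})=\ell(\theta^{-1}c,\theta^nx)\le\ell(y_n)+l .
\]
So the integers $\ell(y_n)-nl$ are non-negative and non-increasing. Hence there is an $n_0$ such that $\ell(y_{n+1})=\ell(y_n)+l$ for all $n\ge n_0$.

Let $n\geq n_0$, and apply \ref{B2} to $c$, $\theta^nx$ and $\theta^{n+1}x$. It gives $y_{n+1}\le y_n*\vartheta^n(w)$. The product $y_n\vartheta^n(w)$ is not reduced, for otherwise $y_{n+1}$ would have length $\ell(y_n)+l+1$. So the Demazure product has length at most $\ell(y_n)+l=\ell(y_{n+1})$, and therefore $y_{n+1}=y_n*\vartheta^n(w)$. Iterating, we find for large $n$ that
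\[
y_{n_0+n}=y_{n_0}*\vartheta^{n_0}(w^{(n)})
\ge\delta(c,\theta^{n_0}c)*\delta(\theta^{n_0}c,\theta^{n_0+n}c')
\ge\delta(c,\theta^{n_0+n}c').
\]

\emph{Step 3.} Apply Proposition \ref{retract} to $x$, with $c$ as the straight alcove. By Step 2, the resulting alcove $e$ of $\calA$ satisfies $\delta(\theta^{-n}c,e)=\delta(\theta^{-n}c,c')$ for large $n$. So $e=c'$. Thus $c\sim x\sim jc'$ for some $j\in J$ with $jc=c$. Applying $j^{-1}$ gives $c\sim c'$.
\end{proof}

\begin{corollary}\label{toblocked}
If $c,d\in\Lambda$ and $c\preceq d$, then $c$ is connected in $X$ to an element of $\Bl(d)$.
\end{corollary}

\begin{proof}
Use induction on $\ell(c,d)$ and Propositions \ref{bump} and \ref{connect}.
\end{proof}

\section{Hodge--Newton irreducibility}\label{HN}

\begin{lemma}\label{transitive}
If $c\in\Bl(d)$, then $\Bl(c)\subset\Bl(d)$.
\end{lemma}

\begin{proof}
Let $e\in\Bl(c)$. Put $u=\delta(e,c)$ and $u'=\delta(e+\mu,c+\mu)$. By \P\ref{positive}, both $c$ and $e+\mu$ are between $e$ and $c+\mu$. So $uv_c=v_eu'$, and both products are reduced. Since $e\preceq c\preceq\theta d$, we have $e\tow_{\theta d}u=c$. With $f=e\tow_{\theta d}v_e$, we obtain
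\[
\theta c=c\tow_{\theta d}v_c=e\tow_{\theta d}(uv_c)=f\tow_{\theta d}u' .
\]
Hence $\theta c$ is between $f$ and $\theta d$. As $\delta(e,f)\le v_e$ and $e\in\Bl(c)$, we have $\ell(f,\theta c)\ge\ell(\theta e,\theta c)$. Adding $\ell(\theta c,\theta d)$ gives $\ell(f,\theta d)\ge\ell(\theta e,\theta d)$. By \eqref{belowv} and the uniqueness in \ref{B3}, it follows that $f=\theta e$.
\end{proof}

\begin{proposition}\label{finite}
If $(\bfb,\bfmu)$ is HN-irreducible, then $\Bl(d)$ is finite for every $d\in\Lambda$.
\end{proposition}

\begin{proof}
Write $\beta_c$ for the barycenter of an alcove $c$. Suppose that $\Bl(d)$ is infinite. Then there is a sequence of alcoves $c\in\Bl(d)$ along which $|\beta_d-\beta_c|\to\infty$ and the direction of $\beta_d-\beta_c$ converges to a unit vector $\eta$.

Since $(c,d)$ is positive, $\langle\alpha,\beta_d-\beta_c\rangle\geq-1$ for all $\alpha>0$. So $\eta$ is dominant. Since $A$ is finite, the vectors $\theta\beta_c-\beta_c$ are bounded. So $\eta\in V^\theta$. Then $\varphi_0\eta$ is a dominant $W_0$-conjugate of $\eta$, so $\varphi_0\eta=\eta$. Together with HN-irreducibility, this gives
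\begin{equation}\label{strict}
(\eta,\mu)=(\eta,\mu^\diamond)>(\eta,\nu).
\end{equation}

Let $W_\eta$ be the group generated by the $s_a$ with $\langle\dot a,\eta\rangle=0$. We claim that $c\tow_{\theta d}v_c\in W_\eta(c+\mu)$ for $c$ far out in the sequence. For such $c$, every affine root $a$ with $\langle\dot a,\eta\rangle>0$ whose wall bounds an alcove within distance $\ell(v_c)$ of $c$ is positive on $\theta d$. Indeed, $\ell(v_c)$ does not depend on $c$, so $a(\beta_c)$ is bounded, while $\langle\dot a,\beta_{\theta d}-\beta_c\rangle\to+\infty$.

Take a minimal gallery $c=e_0,\dots,e_r=c+\mu$, of type $s_1\cdots s_r$, and put $f_i=c\tow_{\theta d}(s_1\cdots s_i)$. We show by induction that $f_i\in W_\eta e_i$. Let $f_{i-1}=ge_{i-1}$ with $g\in W_\eta$, and let $R(e_{i-1},e_i)=\{a\}$. Then $f_i$ is $ge_i$ or $gs_ae_i$. Since $\dot a>0$, we have $\langle\dot a,\eta\rangle\ge0$. If $\langle\dot a,\eta\rangle=0$, both candidates lie in $W_\eta e_i$. Otherwise the gradient of $a\circ g^{-1}$ is also positive on $\eta$, because the linear part of $g$ fixes $\eta$. So $a\circ g^{-1}$ is positive on $\theta d$, and $f_i=ge_i$. This proves the claim.

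As $c$ is blocked, the claim says that $\theta c\in W_\eta(c+\mu)$. The group $W_\eta$ moves points orthogonally to $\eta$, so $(\eta,\theta\beta_c-\beta_c)=(\eta,\mu)$. On the other hand, $(\eta,\theta z-z)$ is independent of $z\in\calA$ because $\eta\in V^\theta$. It equals $(\eta,\nu)$ because $\theta^{m_0}$ is the translation by $m_0\nu$. This contradicts \eqref{strict}.
\end{proof}

\begin{corollary}\label{oneapartment}
If $(\bfb,\bfmu)$ is HN-irreducible, then any two elements of $\Lambda$ are connected in $X$.
\end{corollary}

\begin{proof}
Let $c,c'\in\Lambda$. By Proposition \ref{finite}, the set $\Bl(c)$ has a $\preceq$-minimal element $d$. By Lemma \ref{transitive} we have $\Bl(d)=\{d\}$. Translation by $\xi$ preserves $\delta$ and $\preceq$, and it commutes with $\theta$ and with translation by $\mu$. So $d+n\xi\in\Lambda$ and $\Bl(d+n\xi)=\{d+n\xi\}$ for all $n$. For large $n$, both $c$ and $c'$ are $\preceq d+n\xi$ by Lemma \ref{order}. Corollary \ref{toblocked} gives $c\sim d+n\xi\sim c'$.
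\end{proof}

\section{Proof of main theorem}\label{proofs}

\subsection{The neutral fiber at Iwahori level}

\begin{theorem}\label{connected}
If $(\bfb,\bfmu)$ is HN-irreducible, then $X$ has at most one connected component.
\end{theorem}

\begin{proof}
Suppose that $X\neq\emptyset$. By Lemma \ref{exists} and Proposition \ref{straight}, some $\theta$-stable apartment $\calA$ has a straight alcove $d\in X$. Let $Z$ be any component of $X$, and apply Proposition \ref{straight} to $\calA$, $d$ and $Z$. The resulting apartment $j\calA$ contains the straight alcove $jd=d$ and a straight alcove $c\in Z$. Corollary \ref{oneapartment} for $j\calA$ gives $c\sim d$. So $d\in Z$.
\end{proof}

\subsection{The general case}\label{last}
We now drop the assumption $\kappa_G(b)=[\mu]$.

\begin{theorem}\label{mainmain}
If $(\bfb,\bfmu)$ is HN-irreducible, then
\[
\omega_G\colon\pi_0(X_\mu^\calK(b))\to c_{b,\mu}\pi_1(G)_I^\varphi
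\]
is a bijection for every parahoric $\calK$.
\end{theorem}

\begin{proof}
The map $\kappa_G\colon X^\calK_\mu(b)\to c_{b,\mu}\pi_1(G)_I^\varphi$ is locally constant, so we must show that its fibers are non-empty and connected. By Theorem \ref{He}, they are the images of the fibers at Iwahori level. We may therefore assume that $\bK=\bI$.

Let $g\bI\in X_\mu(b)$, and put $b'=g^{-1}b\varphi(g)$. Then $\kappa_G(b')=[\mu]$. Left multiplication by $g^{-1}$ identifies the fiber through $g\bI$ with $X_\mu(b')\cap\Fl^0$, which is connected by Theorem \ref{connected}.

By Theorem \ref{He}, some fiber is non-empty. The group $\Omega$ normalizes $\bI$ and $\Adm(\mu)$, so $\Omega^\varphi\cong\pi_1(G)_I^\varphi$ acts on $X_\mu(b)$ by right multiplication. It permutes the fibers transitively, so all of them are non-empty.
\end{proof}

\end{document}
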